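\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{mathpazo,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[most]{tcolorbox}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\spare}{\operatorname{spare}}
\newcommand{\cI}{\mathcal I}
\newcommand{\one}{\mathbf 1}

\title{A Polylogarithmic Approximation for Capacitated Clustering\\ under Every Symmetric Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In capacitated clustering, one opens at most $k$ centers and assigns the input points to them without exceeding the capacity of any center. Recent work has determined how well such instances can be summarized by coresets. Much less is known about solving them. For arbitrary hard capacities, polynomial-time algorithms achieve ratio $O(\log k)$ for $k$-median and $O(1)$ for $k$-center, but neither method extends to $k$-means.

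We give a deterministic polynomial-time polylogarithmic approximation for capacitated $k$-means and, more generally, for minimizing any monotone symmetric norm of the connection distances. The algorithm works in every metric space, allows arbitrary hard capacities, and violates neither the capacities nor the number of centers.

The proof uses a hierarchical relaxation that routes small amounts of demand through a tree and charges large amounts their true cost. We show that the regions where this relaxation cannot be rounded exactly contain enough redundant centers to pay for the rounding.
\end{abstract}

\paragraph{Statement on AI Use.}
This paper, including its proofs, was produced by an AI system.

\section{Introduction}

Bounds on cluster sizes are among the most basic constraints in clustering. We are given clients $P$ and candidate centers $F$ in a metric space, a capacity $u_i$ for each $i\in F$, and an integer $k$. We must open at most $k$ centers and assign each client to one of them, with at most $u_i$ clients at center $i$. The capacities are \emph{hard}: each candidate can be opened only once. Minimizing the $\ell_1$, $\ell_2$ and $\ell_\infty$ norm of the connection distances gives capacitated $k$-median, $k$-means and $k$-center.

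The effect of capacities on data reduction is now understood. Prabhu, Schwiegelshohn, Shyam and Waingarten~\cite{PSSW26} showed that capacities do not increase the coreset size for $k$-median and $k$-means in finite metrics. The Euclidean case was settled shortly afterwards~\cite{PSS26}. However, a coreset is again a capacitated instance, and it still has to be solved. One can do this within a constant factor by enumeration~\cite{CL19,DLP25}, in time exponential in $k$.

In polynomial time, only the two extreme objectives are well served. Capacitated $k$-center has a constant-factor approximation~\cite{CHK12,An15}, which works at a single distance threshold. Capacitated $k$-median has an $O(\log k)$-approximation~\cite{Ada19}, which uses random tree embeddings. Squared distances have many relevant thresholds, and tree embeddings do not preserve them.\footnote{The abstract of~\cite{CL19} quotes a logarithmic ratio for both $k$-median and $k$-means. The proofs of this ratio that we know apply only to $k$-median.} For $k$-means with non-uniform hard capacities, we are not aware of any subpolynomial approximation ratio. The recent comparison in~\cite[Table~1]{CMD26} lists no result for this case even with $(1+\eps)k$ centers. In contrast, without capacities every monotone symmetric norm has a constant-factor approximation~\cite{CS19}. This leads to the following question.

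\begin{tcolorbox}[colback=gray!10,colframe=gray!40,boxrule=0.5pt,arc=2pt]
Can objectives beyond $k$-median and $k$-center be approximated well in polynomial time, when arbitrary capacities and the number of centers must both be respected?
\end{tcolorbox}

\subsection{Our Results}

We obtain a polylogarithmic ratio for all monotone symmetric norms. Let $n=|P|+|F|$.

\begin{theorem}\label{thm:norm}
For every monotone symmetric norm, given by a value oracle, capacitated clustering with arbitrary hard capacities has a deterministic polynomial-time $O(\log^{17}n)$-approximation. The solution opens at most $k$ centers and respects all capacities.
\end{theorem}

The hidden constant does not depend on the norm. The theorem covers all $\ell_p$ norms, the sum of the $\ell$ largest distances, and ordered $k$-median. Soft capacities, where a candidate may be opened repeatedly, follow by copying candidates. For sums of powers we get a slightly better bound.

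\begin{theorem}\label{thm:means}
For every fixed $z\ge1$, the same holds for the sum of $z$-th powers of the distances, with ratio $O(\log^{15z}n)$. In particular, capacitated $k$-means has a polylogarithmic approximation.
\end{theorem}

Table~\ref{tab} compares these results with earlier work. We have not optimized the exponents or the running time. We do not obtain a constant ratio, and for $k$-median and $k$-center the earlier bounds remain better.

\begin{table}[ht]
\centering\small
\begin{tabular}{r|c|c|c}
Reference & Objective & Ratio & Restriction\\\hline\hline
\cite{CHK12,An15} & $k$-center & $O(1)$ & none\\
\cite{Ada19} & $k$-median & $O(\log k)$ & none\\
\cite{DL16,DL26} & $k$-median & $\mathrm{poly}(1/\eps)$ & $(1+\eps)$-violation\\
\cite{CMD26} & $k$-means & $O(\log^2(2/\eps))$ & uniform capacities, $(1+\eps)k$ centers\\
\cite{CL19} & $k$-means & $9+\eps$ & time exponential in $k$\\
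\cite{DLP25} & any symmetric norm & $3+\eps$ & time exponential in $k$\\\hline
\textbf{This paper} & any symmetric norm & $\mathrm{polylog}\,n$ & none
\end{tabular}
\caption{Approximation algorithms for clustering with hard capacities in general metrics.}
\label{tab}
\end{table}

\section{Preliminaries and Definitions}\label{sec:prelim}

\paragraph{Notation.}
Let $X$ be the disjoint union of $P$ and $F$, with metric $d$. Distinct points may be at distance zero. We call the points of $F$ \emph{facilities}, and assume that $u_i\in\{1,\dots,n\}$ and that the instance is feasible. We also assume that $n$ exceeds a suitable absolute constant, since smaller instances can be solved by enumeration. Put $L=\lceil\log_2n\rceil$.

For a vector $\xi$, write $\xi(U)=\sum_{p\in U}\xi_p$. Vectors on subsets of $X$ are extended by zero. We call $\xi$ \emph{balanced} if $\xi(X)=0$. For a flow $\phi$, let $\partial\phi(p)$ be the outflow minus the inflow at $p$.

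\paragraph{Convex Costs.}
Until Section~\ref{sec:norms}, we fix an efficiently computable, convex, nondecreasing function $\psi$ with $\psi(0)=0$ and $\psi(d(p,p'))\le n$ for all $p,p'\in X$. The natural relaxation is
\begin{equation}\label{eq:lp}
\sum_{i\in F}x_{ji}=1,\quad 0\le x_{ji}\le y_i\le1,\quad
\sum_{j\in P}x_{ji}\le u_iy_i,\quad y(F)\le k,\quad
\sum_{j,i}x_{ji}\psi(d(j,i))\le1 .
\end{equation}
We call its integer points \emph{target solutions}. Define the integer \emph{length} of a pair by
\[
c(p,p')=1+\lfloor n\,\psi(d(p,p')/6)\rfloor\le n^2+1 .
\]
Lengths need not satisfy the triangle inequality. By Jensen's inequality, however, a walk from $p$ to $p'$ with at most $R$ edges and total length $E$ gives
\begin{equation}\label{eq:jensen}
n\,\psi\bigl(d(p,p')/(6R)\bigr)\le E/R .
\end{equation}

\section{Technical Overview}

\subsection{Small Flows Have Linear Cost}

Place $m$ clients at unit spacing on a line, each on a full facility. Shifting every client by one step moves one unit of load across the line at squared cost about $m$, whereas a direct move costs $m^2$. So the price of moving one unit is a shortest-path distance for the lengths $c$, and this metric does embed into trees. The same price does not apply to many units, because the clients along the path can relay only a limited amount.

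We therefore build a binary hierarchy of clusters. Each cluster $A$ has a scale $\Delta_A$ and a threshold $\tau_A$, and roughly $\tau_A$ units can be moved across $A$ at cost $\Delta_A$ each. All rounding errors will be flows of this kind. Lemma~\ref{lem:route}, a discrete analogue of the dynamic formulation of optimal transport~\cite{BB00}, converts them into an assignment.

\subsection{A Relaxation for Small and Large Flows}

For each cluster, we tabulate the possible values of the number of centers, the load, the boundary traffic and the cost. A table entry must pass two tests. It must be obtainable from entries of the two children, as in a dynamic program. It must also be realized by a fractional solution that pays the true assignment costs and lies in the convex hull of the table of every subcluster.

We round from the top down. In a cheap cluster little flow can cross between the children, so we follow the dynamic program. In an expensive cluster we follow the fractional solution. An extreme-point argument of Shapley--Folkman type~\cite{Sta69} shows that each expensive cluster is responsible for only polylogarithmically many fractional facilities.

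\subsection{Removing the Fractional Facilities}

Two fractional facilities can be merged by shifting opening and load to the one with larger capacity, as in~\cite{CHK12,An15}. We can afford this only when the smaller capacity is not much larger than $\tau_A$. Large facilities are thus the main obstacle, and we distinguish two cases.

If the large facilities of a cluster are almost full in the fractional solution, we require them to be open. An exchange argument shows that this requirement is nearly free. Otherwise, the cluster has substantial spare capacity. By the definition of $\tau_A$, it is also close to many centers of load at most about $\tau_A$. Closing these centers and sending their load to the spare capacity saves many centers. We choose a price $\lambda$ at which the savings cover all centers lost in rounding, while the cost of obtaining them stays polylogarithmic.

The hierarchy and the two cases depend on the fractional solution. We resolve this dependence with the round-or-cut method~\cite{CFLP00,ASS17,Li15}.

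\section{Capacitated Clustering with Convex Costs}

Both main results follow from the next theorem.

\begin{theorem}\label{thm:convex}
If a target solution exists, then one can find in deterministic polynomial time a set of at most $k$ facilities and a capacity-respecting assignment $\sigma$ to them with
\[
\sum_{j\in P}\psi\bigl(d(j,\sigma(j))/\alpha\bigr)\le1,\qquad\text{where }\alpha=O(L^{15}).
\]
\end{theorem}

Fix a rational point $(\bar x,\bar y)$ of \eqref{eq:lp}. Write $\bar s_i=\sum_j\bar x_{ji}$ and $\spare(U)=\sum_{i\in U}(u_i-\bar s_i)$. The construction below depends on this point.

\paragraph{Anchors.}
We start with standard filtering~\cite{LV92,CGTS02}. Let $r_j$ be the least radius within which at least half of client $j$ is assigned. Then $\sum_j\psi(r_j)\le2$. Scan the clients by increasing $r_j$, and make $j$ an \emph{anchor} if its distance to every earlier anchor exceeds $2r_j$. Let $V$ be the set of anchors, and let $a(p)$ be an anchor nearest to $p$. For $v\in V$, put
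\[
F_v=\{i\in F:d(v,i)\le r_v\},\qquad \mu_v=\bigl\lceil\bar s(\{i:a(i)=v\})\bigr\rceil .
\]
Every $i\in F_v$ has $a(i)=v$. Hence the sets $F_v$ are disjoint, $\bar y(F_v)\ge1/2$, and $\mu_v\le2\bar s(\{i:a(i)=v\})$. Any two of the points $j,i,a(j),a(i)$ are within distance $6\max\{d(j,i),r_j\}$. For each choice $p,p'$ of two of these four points, we therefore have
\begin{equation}\label{eq:filter}
\sum_{j,i}\bar x_{ji}\,c(p,p')\le4n .
\end{equation}

\paragraph{The Hierarchy.}
We use a full binary tree with leaf set $X$. A \emph{cluster} is the set of leaves below a node. Each cluster $A$ has an integer \emph{scale} $\Delta_A\le4n^2$ and a set $N(A)\subseteq V$. Leaves have $\Delta_A=0$ and $N(A)=\emptyset$, and all other scales are positive. Let $\Delta(p,p')$ be the scale of the smallest cluster containing $p$ and $p'$. Put
\[
A^+=A\cup N(A)\cup\bigcup_{v\in N(A)}F_v\quad\text{if }|N(A)|\ge2,\qquad A^+=A\quad\text{otherwise}.
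\]

\begin{lemma}[Hierarchy]\label{lem:tree}
One can construct such a tree in polynomial time so that, for an integer $h=\Theta(L^2)$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item Every point lies in at most $h$ clusters, and every anchor lies in at most $h$ sets $N(A)$. If $H\subseteq A$, then $\Delta_H\le\Delta_A$ and $N(H)\subseteq N(A)$.
\item The set $A^+$ is contained in a cluster of scale $\Delta_A$. Any two points of $A^+$ are joined by a simple path of length $O(\Delta_A)$ with at most one interior vertex outside $N(A)$.
\item $\sum_{j,i}\bar x_{ji}\Delta(j,i)=O(nL^2)$.
\end{enumerate}
\end{lemma}

By (i), $\Delta$ is an ultrametric. Define $W(x)=\sum_{j,i}x_{ji}(c(j,i)+\Delta(j,i))$, and fix an integer $\bar W=\Theta(nL^2)$ with $W(\bar x)\le\bar W$. Our parameters are
\[
\kappa=128h,\qquad K=2\kappa h,\qquad M=32K,\qquad \Gamma=10h^2M .
\]
Let $\tau_A$ be the $K$-th smallest value of $\mu_v$ over $v\in N(A)$. If $|N(A)|<K$, put $\tau_A=\infty$ and read $\tau_A\Delta_A$ as $\infty$. Note that $\tau_H\ge\tau_A$ for $H\subseteq A$. Let
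\[
T_A=\{i\in A\cap F:u_i\ge K\tau_A\}.
\]
We call $A$ \emph{loose} if $\tau_A<\infty$ and $\spare(T_A)\ge K\tau_A$.

\paragraph{The Price and the Donors.}
Let $\nu(\lambda)$ be the largest number of disjoint loose clusters with $\tau_A\Delta_A\le\lambda$. Let $q\in\{1,2,4,\dots\}$ be the smallest value with $\nu(\bar W/q)<q$, and put $\lambda=\bar W/q$. Such a value exists because $\nu\le n$.

We now select the clusters in which centers will be saved, called \emph{donors}. If $q=1$, there are none. Otherwise, take $q/2$ disjoint loose clusters $C$ with $\tau_C\Delta_C\le2\lambda$, which exist by the minimality of $q$. Each $N(C)$ contains $K$ anchors with $\mu_v\le\tau_C$, and an anchor lies in at most $h$ of these sets. By Hall's theorem, we can give each $C$ its own $2\kappa$ such anchors. Color half of them red and half blue, and give $F_v$ the color of $v$.

For each $C$, the facilities of one of the two colors account for at most half of $\spare(T_C)$. Choose a color that has this property for at least half of the clusters. These clusters are the donors, so there are between $q/4$ and $q/2$ donors. For a donor $C$, let $D_C$ be the union of its $\kappa$ sets $F_v$ of the chosen color. Put
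\[
D=\bigcup_CD_C,\qquad T'_C=T_C\setminus D,\qquad Z_C=D_C\cup T'_C\subseteq C^+ .
\]
The sets $Z_C$ are disjoint, and
\begin{equation}\label{eq:donor}
\bar y(D_C)\ge\kappa/2,\qquad \bar s(D_C)\le\kappa\tau_C,\qquad \spare(T'_C)\ge K\tau_C/2 .
\end{equation}

\paragraph{Types of Clusters.}
\begin{itemize}
\item A cluster is \emph{top} if it contains a donor or a loose cluster $A$ with $\tau_A\Delta_A\le\lambda$.
\item The \emph{frontier} consists of the maximal clusters that are not top.
\item A \emph{block} is a cluster that is maximal among the non-top clusters with $\tau_A\Delta_A\le\lambda$.
\item A cluster that is neither top nor a leaf is \emph{inner} if it is contained in a block, and \emph{outer} otherwise. In particular, blocks are inner.
\end{itemize}
Blocks are not loose, and outer clusters have $\tau_A\Delta_A>\lambda$. The minimal loose clusters with $\tau_A\Delta_A\le\lambda$ are disjoint, so there are at most $q-1$ of them. Hence there are at most $h(q-1+q/2)$ top clusters, and the frontier has at most $2hq$ members. If $q=1$, no cluster is top and the frontier is $\{X\}$.

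Define the \emph{width} of an outer or inner cluster by
\[
t_A=M\lambda/\Delta_A\quad\text{if $A$ is outer},\qquad
t_A=M\tau_B\quad\text{if $A$ lies in the block $B$}.
\]
In both cases $t_A\le M\tau_A$. A facility $i\notin D$ in a block $B$ is \emph{huge} if $u_i\ge M\tau_B$.

\paragraph{Plans.}
A \emph{direct arc} $(j,i)\in P\times F$ has weight $c(j,i)+\Delta(j,i)$. A \emph{transfer arc} $(i,i')$ joins two facilities of one block and has weight $\Delta(i,i')$. An arc \emph{belongs} to the smallest cluster containing its ends.

\begin{definition}[Plan]
A \emph{plan} on a cluster $A$ consists of a flow $\phi\ge0$ on the arcs inside $A$, vectors $y,s$ on $A\cap F$, and a vector $\zeta$ on $A$, subject to the following conditions.
\begin{enumerate}[label=(\roman*)]
\item $0\le y_i\le1$ and $0\le s_i\le u_iy_i$. Moreover, $y_i=1$ for huge $i$ and $y_i=0$ for $i\in D$.
\item Every client sends at most one unit. The transfer arcs belonging to an inner cluster $H$ carry at most $t_H$ units in total.
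\item The \emph{imbalance} $\xi=\one_{P\cap A}-s-\partial\phi$ satisfies $|\xi_p|\le\zeta_p$ for all $p\in A$.
\end{enumerate}
Its \emph{record} is $\rho=(m,b,g,w)$, where $m=y(A)$ is the \emph{count}, $b=s(A)$ is the \emph{load}, $g=\zeta(A)$, and $w$ is the total weight of $\phi$.
\end{definition}

Note that $\xi(A)=|P\cap A|-b$ and $\|\xi\|_1\le g$. To \emph{restrict} a plan to a subcluster $H$, keep the data inside $H$ and increase each $\zeta_p$ by the flow on the discarded arcs at $p$. Restriction is linear and transitive, and it produces a plan.

Put $\Phi_A(\rho)=2w+\Delta_Ag$. If a plan on $A$ has record $\rho$ and its restrictions to the children have records $\rho_1,\rho_2$, then
\begin{equation}\label{eq:split}
m_1+m_2=m,\qquad b_1+b_2=b,\qquad \Phi_A(\rho_1)+\Phi_A(\rho_2)\le\Phi_A(\rho).
\end{equation}
Indeed, each unit on an arc belonging to $A$ adds $2$ to $g_1+g_2$ and has weight at least $\Delta_A$.

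\begin{definition}[Tables and valid plans]
We define both notions from the leaves upward. The \emph{table} $\cI_A$ consists of the vectors $\rho\in\{0,\dots,n^4\}^4$ such that
\begin{enumerate}[label=(\roman*)]
\item $\rho$ is the record of a plan on $A$ whose restrictions to the children are valid, and
\item if $A$ has children $H_1,H_2$, then \eqref{eq:split} holds for some $\rho_1\in\cI_{H_1}$ and $\rho_2\in\cI_{H_2}$.
\end{enumerate}
A plan on $A$ is \emph{valid} if its restrictions to the children are valid and its record lies in $\conv\cI_A$.
\end{definition}

Validity is a linear program of polynomial size, with one convex-hull constraint per subcluster. So all tables can be computed in polynomial time. By convexity, every point of $\conv\cI_A$ is the record of a valid plan, which we can compute. By \eqref{eq:split} and induction, an integral plan is valid whenever the records of all its restrictions have entries at most $n^4$. Its record then lies in the table itself.

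\subsection{Analysis}

The proof of Theorem~\ref{thm:convex} has three steps. We first find a plan that has centers to spare, and whose imbalance is confined to the donors.

\begin{definition}
A valid plan on $X$ is \emph{admissible} if
\begin{enumerate}[label=(\roman*)]
\item $w\le6\bar W$;
\item $\zeta$ vanishes outside $\bigcup_CZ_C$, and each donor satisfies $\xi(Z_C)\le0$ and $\zeta(Z_C)\le2\kappa\tau_C$;
\item either $q>1$ and $m\le k-4hq$, or $q=1$, $m\le k$ and the record lies in $\cI_X$.
\end{enumerate}
\end{definition}

\begin{lemma}[Plan or cut]\label{lem:plan}
In polynomial time, one can find an admissible plan or a linear inequality that is satisfied by all target solutions and violated by $(\bar x,\bar y)$.
\end{lemma}

Next, we round the plan to a set of facilities, with errors that are small at every cluster.

\begin{definition}
A set $S\subseteq F$ is \emph{routable} if there are a vector $s$ supported on $S$ with $0\le s\le u$, a flow $\phi\ge0$ on direct arcs, and a balanced vector $\eta_A$ for each non-leaf cluster, such that:
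\begin{enumerate}[label=(R\arabic*)]
\item $\one_P-s\le\partial\phi+\sum_A\eta_A$ coordinatewise.
\item Every client sends at most $\Gamma$ units of $\phi$. If $\tau_A=\infty$, then $\eta_A$ is supported on $A$. Otherwise, it is supported on $A^+$ and $\|\eta_A\|_1\le\Gamma\tau_A$.
\item $\sum_{j,i}c(j,i)\phi_{ji}+\sum_A\Delta_A\|\eta_A\|_1\le Kh\Gamma n$.
\end{enumerate}
\end{definition}

\begin{lemma}[Rounding]\label{lem:round}
From an admissible plan, one can compute a routable set of at most $k$ facilities in polynomial time.
\end{lemma}

Finally, we turn the errors into short moves of individual clients.

\begin{lemma}[Routing]\label{lem:route}
If $S$ is routable, then there is a fractional assignment $x$ of the clients to $S$ that respects the capacities and has $\sum_{j,i}x_{ji}\psi(d(j,i)/\alpha)\le1$, where $\alpha=O(Kh\Gamma L)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
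Run the ellipsoid method (Lemma~\ref{lem:gls}) on the convex hull of the target solutions. If a query point violates \eqref{eq:lp}, return a violated constraint. Otherwise, apply Lemma~\ref{lem:plan} to it, and either return the inequality or stop with an admissible plan. The hull is nonempty and none of its points can be separated from it. So we obtain an admissible plan in polynomial time.

Lemma~\ref{lem:round} gives a routable set $S$ with $|S|\le k$. By Lemma~\ref{lem:route} and the integrality of minimum-cost flows, the cheapest assignment to $S$ for the costs $\psi(d/\alpha)$ has cost at most $1$. Since $h=O(L^2)$, $K=O(L^4)$ and $\Gamma=O(L^8)$, we have $\alpha=O(L^{15})$.
\end{proof}

It remains to prove the four lemmas.

\subsection{Building the Hierarchy: Proof of Lemma~\ref{lem:tree}}

\begin{proof}
Consider the complete graph on $V$ with lengths $c$. Give an edge the weight $\sum\bar x_{ji}$, summed over the pairs with $\{a(j),a(i)\}$ equal to that edge. By \eqref{eq:filter}, the weighted total length is at most $4n$.

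Start with the partition $\{V\}$ at the lowest level $\ell$ with $2^\ell\ge n^2+1$. Obtain the partition at each level $\ell\ge0$ below it by applying region growing (Lemma~\ref{lem:region}) with radius $2^\ell$ to the parts of level $\ell+1$. Each part $U$ of level $\ell$ then has a rooted spanning tree $Y$ of radius at most $2^\ell$. The edges first cut at level $\ell$ have weight $O(nL/2^\ell)$.

The \emph{cell} of $U$ is $\{p:a(p)\in U,\ c(p,a(p))\le2^\ell\}$. Its \emph{pieces} are the cells of level $\ell-1$ inside it, together with its remaining points as singletons. Attach a subcell to $Y$ at its own root, and attach a remaining point $p$ at $a(p)$. Sort the pieces by the preorder of their attachment vertices, and build a balanced binary tree over this list. Every interval of at least two pieces in this tree is a cluster $A$ of scale $2^\ell$. A cell with a single piece creates no new cluster.

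Let $Y_A$ be the minimal subtree of $Y$ containing the attachment vertices of $A$. Let $N(A)$ consist of the anchors of the subcells in $A$, and of the vertices of $Y_A$ other than its highest vertex.

(i) There are $O(L)$ levels, each contributing $O(L)$ depths. Monotonicity follows from the definitions. Fix an anchor $v\in U$ and a depth of the binary tree over the pieces. At most one interval contains the subcell of $v$. The parent edge of $v$ lies in $Y_A$ only if $A$ has pieces attached both inside and outside the subtree of $v$. The pieces attached inside are consecutive, so this holds for at most two intervals. Hence $v$ lies in $O(L^2)$ sets $N(A)$.

(ii) Each point of $A\cup N(A)$ lies in the cell of $U$. It reaches $Y_A$ by an edge to its anchor and, if needed, a path in the tree of its subcell. This has length $O(2^\ell)$, and $Y_A$ has diameter at most $2^{\ell+1}$. All interior vertices used lie in $N(A)$, except possibly the highest vertex of $Y_A$.

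If $|N(A)|\ge2$, each $v\in N(A)$ has a neighbor $v'$ in $Y$, and $d(v,v')>2r_v$. So $c(i,v)\le c(v,v')\le2^\ell$ for all $i\in F_v$. Thus $F_v$ also lies in the cell and is joined to $v$ by short edges. The cell is a cluster of scale $\Delta_A$.

(iii) If $a(j)$ and $a(i)$ are first separated at level $\ell$, then
$\Delta(j,i)\le2c(j,a(j))+2c(i,a(i))+2^{\ell+1}$.
The last term is absent if they are never separated. Now sum over $j$ and $i$, using \eqref{eq:filter} and the bound on the weight cut at each level.
\end{proof}

\subsection{Finding a Plan or a Cut: Proof of Lemma~\ref{lem:plan}}

We convert every target solution into a valid plan, with guarantees that are affine in the solution. Let $F_{\rm top}$ be the set of huge facilities in blocks whose parent is top. For a point $(x^*,y^*)$ with loads $s^*_i=\sum_jx^*_{ji}$, define
\[
W^*=W(x^*)+\bar W,\qquad
\beta_C=\frac{\bar s(D_C)}{\spare(T'_C)}\sum_{i\in T'_C}(u_i-s^*_i).
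\]
By \eqref{eq:donor}, the fraction is at most $1/2$.

\begin{claim}\label{clm:convert}
For every target solution $(x^*,y^*)$, there is a valid plan on $X$ with $\zeta=0$ outside $\bigcup_CZ_C$ and
\begin{gather}
w\le2W^*,\qquad \xi(Z_C)\le s^*(D_C)-\beta_C,\qquad \zeta(Z_C)\le s^*(D_C)+\beta_C,\label{eq:aff1}\\
m\le k+\sum_{i\in F_{\rm top}}(1-y^*_i)+\frac{4W^*}{M\lambda}-\frac{y^*(D)}2+\sum_C\Bigl(1+\frac{\beta_C}{K\tau_C}\Bigr).\label{eq:aff2}
\end{gather}
If $q=1$, its record lies in $\cI_X$.
\end{claim}

\begin{proof}
Blocks are disjoint and not loose. Hence the integrality of minimum-cost flows, applied to $\bar x$, gives an integral assignment $\hat x$ with $W(\hat x)\le\bar W$ whose loads $\hat s\le u$ satisfy
\begin{equation}\label{eq:hat}
\sum_{i\in T_B}(u_i-\hat s_i)\le K\tau_B\qquad\text{for every block }B .
\end{equation}
This assignment may use any number of facilities.

For each client, draw an edge from its facility in $\hat x$ to its facility in $x^*$. Decompose these edges into cycles and paths, so that $(\hat s_i-s^*_i)^+$ paths start at $i$ and $(s^*_i-\hat s_i)^+$ paths end at $i$. The \emph{span} of a path from $i$ to $i'$ is $\Delta(i,i')$. By the triangle inequality for $\Delta$, the spans sum to at most $W^*$. To \emph{revert} a path, assign its clients as in $\hat x$. This moves one unit of load from its end to its start and changes no other load. We modify $(x^*,y^*)$ in three steps.

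\emph{Step 1: opening the huge facilities.}
Open every closed huge facility $i$. Let $B$ be its block and $\tau=\tau_B$. By \eqref{eq:hat}, at least $31K\tau$ paths start at $i$, and at most $K\tau$ of them end in $T_B$. Call $i$ \emph{exporting} if at least $8K\tau$ of its paths end outside $B$.

Suppose that $i$ is exporting. Then $B$ has a parent $A$, which is top or outer. If $A$ is outer, then $\tau\Delta_A\ge\tau_A\Delta_A>\lambda$, so the paths of $i$ have total span at least $8K\lambda=M\lambda/4$. The number of exporting facilities is therefore at most
\[
\sum_{i\in F_{\rm top}}(1-y^*_i)+4W^*/(M\lambda).
\]

If $i$ is not exporting, at least $16K\tau$ of its paths end in $B\setminus T_B$. Revert the $8K\tau$ of these with the smallest span. Let $H_i\subseteq B$ be the smallest cluster containing $i$ and the ends of the reverted paths. At least $8K\tau$ other paths of $i$ have span at least $\Delta_{H_i}$. Summing over the non-exporting facilities of all blocks gives
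\begin{equation}\label{eq:span}
\sum_iK\tau_{B(i)}\Delta_{H_i}\le W^*,
\end{equation}
where $B(i)$ is the block of $i$.

\emph{Step 2: closing one facility for each non-exporting one.}
Fix a block $B$, and again write $\tau=\tau_B$. The \emph{relief} of a facility is the number of reverted paths ending there. A facility with positive relief is open in $y^*$, and its capacity and relief are below $K\tau$. List these facilities of $B$ in the left-to-right order of the leaves. Cut the list greedily into consecutive \emph{groups} of total relief in $[K\tau,2K\tau)$, leaving a remainder of relief below $K\tau$. Every group has at least two members.

A cluster that contains $H_i$ for $p\ge1$ different facilities $i$ has relief at least $8pK\tau$. At most $4K\tau$ of this lies outside the groups that the cluster contains entirely. So it contains at least $4p-2\ge p$ groups. The sets $H_i$ are laminar, so Hall's theorem assigns to each $i$ a distinct group inside $H_i$.

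In each assigned group, close one member, choosing one outside $D$ if possible. Its current load is less than $K\tau$ minus its relief, and hence less than the relief of the other members. Forward this load to them on transfer arcs, so that no load exceeds its value in $s^*$. By \eqref{eq:span}, the transfers have total weight at most $W^*$. The direct arcs also have weight at most $W^*$. At most one group meets both children of a cluster $H$, so the transfers belonging to $H$ total at most $K\tau\le t_H$.

At this point the imbalance is zero, and the count has increased only by the number of exporting facilities. At least $y^*(D)/2$ facilities of $D$ are still open. Loads have increased only at newly opened huge facilities, which are at most one quarter full. In particular, $u_i-s_i\ge\frac34(u_i-s^*_i)$ for every $i$.

\emph{Step 3: using the donors.}
Keep the flow fixed and set $y_i=s_i=0$ on $D$. This lowers the count by at least $y^*(D)/2$. It creates a nonnegative imbalance of total at most $s^*(D_C)$ on each $D_C$.

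Next, choose a random $\beta'_C\in\{\lfloor\beta_C\rfloor,\lceil\beta_C\rceil\}$ with mean $\beta_C$, and raise $s$ on $T'_C$ by $\beta'_C$ units in total. This is possible because $\sum_{i\in T'_C}(u_i-s_i)$ is an integer and is at least $\beta_C$. Filling one facility at a time opens at most $1+\beta'_C/(K\tau_C)$ facilities. Put $\zeta=|\xi|$.

Every outcome is an integral plan whose restrictions have records with entries $O(n^3)$, so it is valid. The expected plan is valid and satisfies \eqref{eq:aff1} and \eqref{eq:aff2}. If $q=1$, there are no donors and the plan is integral.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:plan}]
Suppose first that $q=1$. If $\cI_X$ contains a record with $m\le k$, $g=0$ and $w\le6\bar W$, we obtain an admissible plan. By Claim~\ref{clm:convert}, any target solution with $W(x^*)\le2\bar W$ yields such a record, since its count is an integer and is at most $k+12/M<k+1$. So if there is no such record, we return the inequality $W(x)\ge2\bar W$.

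Now let $q>1$. Let $Q$ be the set of all points $(x^*,y^*)$ for which there is a valid plan as in Claim~\ref{clm:convert}. The conditions are jointly linear in the point and the plan. Thus $Q$ is the projection of an explicit polyhedron of polynomial size, and it contains all target solutions. If $(\bar x,\bar y)\notin Q$, linear programming duality gives a separating inequality.

Otherwise, we obtain a plan satisfying \eqref{eq:aff1} and \eqref{eq:aff2} at $(\bar x,\bar y)$. At this point $W^*\le2\bar W$ and $\beta_C=\bar s(D_C)\le\kappa\tau_C$, which gives the first two conditions of admissibility. For the huge facilities of a block $B$, we have
\[
\sum_i(1-\bar y_i)\le\spare(T_B)/(M\tau_B)\le1 .
\]
Blocks with a top parent lie on the frontier, so there are at most $2hq$ of them. By \eqref{eq:donor}, $\bar y(D)/2\ge\kappa q/16=8hq$. Hence
\[
m\le k+2hq+8q/M-8hq+q\le k-4hq.\qedhere
\]
\end{proof}

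\subsection{Rounding a Plan: Proof of Lemma~\ref{lem:round}}

We give every cluster $A$ a valid plan, with record $\rho_A$ and imbalance $\xi_A$. Write $\Phi(A)=\Phi_A(\rho_A)$. Top and frontier clusters receive the restrictions of the admissible plan.

Each $Z_C$ lies in a top cluster of scale $\Delta_C$, so the frontier clusters meeting it have scale at most $\Delta_C$. An arc between two frontier clusters has weight at least the scale of either. Therefore
\begin{equation}\label{eq:phi0}
\Phi_0:=\sum_{A\text{ frontier}}\Phi(A)\le12\bar W+\sum_C2\kappa\tau_C\Delta_C\le(12+2\kappa)\bar W<M\bar W=qM\lambda .
\end{equation}

\paragraph{Passing Plans Down.}
We process the outer and inner clusters by increasing depth. Call $A$ \emph{heavy} if $\Phi(A)\ge t_A\Delta_A$. Call it \emph{passive} if $\rho_A\in\cI_A$ and it is not heavy, and \emph{active} otherwise.

The children of a passive cluster receive records from their tables that satisfy \eqref{eq:split}, together with valid plans for these records.

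Active clusters are organized into \emph{teams}. All active outer clusters form one team. An active inner cluster that is heavy or is a block starts a new team, and is its \emph{leader}. Any other active inner cluster has its record outside its table. Its parent is then inner and active, and it joins the team of its parent.

The $r$ members of a team at the current depth are processed together. First restrict their plans to their children. Call a child $H$ of $A$ \emph{free} if its restricted record has $g\le t_A$. The other children keep their restricted plans. For the free children, choose new records
\[
\rho_H\in\conv\cI_H\cap\{g\le t_A\}
\]
subject to at most $r+1$ equations. For each member, the total load of its children must stay the same, and the total count of all $2r$ children must stay the same. We take a vertex of this polytope that minimizes $\sum\Phi_A(\rho_H)$, and we give the free children valid plans with the new records.

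Call a child $H$ of $A$ \emph{exceptional} if $\rho_H\notin\cI_H$ and its record has $g<t_A$.

\begin{claim}\label{clm:vertex}
At most $r+1$ of the $2r$ children are exceptional.
\end{claim}

\begin{proof}
The chosen vertex lies in a face of dimension at most $r+1$ of the product of the polytopes $\conv\cI_H\cap\{g\le t_A\}$. So all but $r+1$ of the new records are vertices of their own polytopes. Such a vertex lies in $\cI_H$ or has $g=t_A$. Children that are not free have $g>t_A$.
\end{proof}

For a child $H$ of a non-top cluster $A$, put $\Psi(H)=\Phi_A(\rho_H)\ge\Phi(H)$. On the frontier, put $\Psi=\Phi$. The restricted records are feasible in each minimization. So by \eqref{eq:split}, the total $\Psi$ of the children in any step is at most the total $\Phi$ of the parents. By induction,
\begin{equation}\label{eq:pot}
\text{the non-top clusters at any one depth have total }\Psi\text{ at most }\Phi_0 .
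\end{equation}

Call the blocks and the leaves outside blocks \emph{terminals}. They partition $X$, and their counts sum to the count of the admissible plan. A terminal $A$ is \emph{unsettled} if $\rho_A\notin\cI_A$.

\begin{claim}\label{clm:count}
There are at most $4hq$ unsettled terminals, and there are none if $q=1$.
\end{claim}

\begin{proof}
Consider an active outer cluster or an unsettled terminal that is not on the frontier. Its parent is outer. If it is a heavy outer cluster, it has $\Psi\ge M\lambda$. Otherwise, its record is outside its table, so its parent is active. Then it is exceptional, or its record has $g$ at least the width of its parent, which again gives $\Psi\ge M\lambda$. By \eqref{eq:phi0} and \eqref{eq:pot}, fewer than $q$ clusters at each depth have $\Psi\ge M\lambda$.

If $q=1$, the record of the root is in its table and no outer cluster is heavy. So all outer clusters are passive, and no terminal is unsettled.

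If $q>1$, the root is top. Let $a_e$, $f_e$ and $n_e$ be the numbers of active outer clusters, unsettled terminals and frontier clusters at depth $e$. Claim~\ref{clm:vertex} gives
\[
a_{e+1}+f_{e+1}\le a_e+1+q+n_{e+1}.
\]
Summing over the depths gives $\sum_ef_e\le h+hq+2hq\le4hq$.
\end{proof}

\paragraph{Merging Fractional Facilities.}
The plans of the leaves define vectors $y$ and $s$ on $F$ with $0\le s_i\le u_iy_i$. If $A$ is a leader, every team with a member inside $A$ lies entirely inside $A$. Hence $y(A)$ equals the count in $\rho_A$.

Process the leaders from the bottom up. While a leader $A$ contains two facilities $i,i'$ with fractional $y$-values, say with $u_i\le u_{i'}$, move
\[
\delta=\min\{y_i,1-y_{i'}\}\text{ units of }y\qquad\text{and}\qquad\min\{s_i,\delta u_i\}\text{ units of }s
\]
from $i$ to $i'$. This preserves $y(A)$ and the constraints on $s$, and makes at least one of the two values integral. A fractional facility is not huge and is not in $D$, so less than $t_A$ units of load are moved.

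Once its subtree has been processed, an inner cluster or a leaf whose record lies in its table contains no fractional facility. For a leaf this is immediate, and for a passive cluster it follows by induction. The only other possibility is a leader, which has at most one fractional facility and an integral count.

By Claim~\ref{clm:vertex}, an inner team grows by at most one member per depth, since every member other than the leader is exceptional. So the team has at most $h^2$ members. Each child of a member that is outside the team is a leaf, a leader or a passive cluster, and contains at most one fractional facility. Thus each leader performs at most $2h^2$ moves.

Let $S=\{i:y_i>0\}$. Each unsettled terminal now contains at most one fractional facility, and the other terminals contain none. By Claim~\ref{clm:count} and admissibility, $|S|\le k$.

\paragraph{The Set $S$ Is Routable.}
For a top or active cluster $A$, let $\phi_A$ be the flow of its plan on the direct arcs belonging to $A$. For a passive cluster, let $\phi_A=0$. If $H_1,H_2$ are the children of $A$, define $\eta_A$ by
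\begin{equation}\label{eq:eta}
\xi_{H_1}+\xi_{H_2}=\xi_A+\partial\phi_A+\eta_A .
\end{equation}
This vector is supported on $A$. It is balanced because the loads of the children sum to the load of $A$. We bound it in each case.
\begin{itemize}
\item If $A$ is top, then $\eta_A=0$.
\item If $A$ is passive, then $\|\eta_A\|_1\le2\Phi(A)/\Delta_A<2t_A$ by \eqref{eq:split}.
\item If $A$ is active, then $\eta_A$ is the change in the imbalances of its free children, plus $\partial$ of the transfers belonging to $A$. Hence $\|\eta_A\|_1\le6t_A$ and $\Delta_A\|\eta_A\|_1\le2\Phi(A)+\Psi(H_1)+\Psi(H_2)$.
\end{itemize}
Let $\phi=\sum_A\phi_A$. Every client sends at most $h$ units of $\phi$. Summing \eqref{eq:eta} shows that, before the merging,
\[
\one_P-s=\xi_X+\partial\phi+\sum_A\eta_A .
\]
By \eqref{eq:pot}, these flows and vectors contribute $O(hM\bar W)$ to (R3).

We make two additions. First, for each leader $A$, add to $\eta_A$ the change that its moves make to $-s$. This change is balanced and has norm at most $4h^2t_A$. For a heavy leader, it contributes at most $4h^2\Phi(A)$ to (R3). Any other leader is an unsettled block and contributes at most $4h^2M\lambda$. By \eqref{eq:pot} and Claim~\ref{clm:count}, the total is $O(h^3M\bar W)$.

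Second, for each donor $C$, let $\eta_C$ be the restriction of $\xi_X$ to $Z_C$, increased at one point so that it is balanced. This is possible because $\xi_X(Z_C)\le0$. It is supported on $C^+$ and has norm at most $4\kappa\tau_C$. These vectors contribute $O(\kappa\bar W)$ to (R3), and their sum is at least $\xi_X$.

Now (R1) holds. So does (R2), since $(6+4h^2)t_A\le\Gamma\tau_A$ and $4\kappa\le\Gamma$. The left side of (R3) is $O(h^3MnL^2)$. This is at most $Kh\Gamma n=10Kh^3Mn$ for large $n$, because $K=\Theta(L^4)$.

Finally, the procedure solves polynomially many linear programs, and earlier solutions enter later programs only through the right-hand side. If we take basic solutions, a common denominator of all numbers grows by polynomially many bits per program. Hence the running time is polynomial.\qed

\subsection{From Flows to Assignments: Proof of Lemma~\ref{lem:route}}

\begin{proof}
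Write each $\eta_A$ as $\partial$ of a flow of value $\|\eta_A\|_1/2$ from its positive to its negative coordinates. Call the arcs of this flow \emph{$A$-hops}. By (R1), the hops and $\phi$ together have net outflow at least $1$ at each client and at least $-s_i$ at each facility. From a path decomposition, keep one unit of paths starting at each client. These paths end at facilities, and at most $s_i$ units end at $i$. We will mark \emph{stops} on them so that consecutive stops are few edges apart and no client is used as a stop too often.

\emph{Expanding the hops.}
Consider a maximal run of consecutive hops whose clusters have $\tau_A=\infty$. Consecutive clusters in the run intersect, so one cluster $A$ of the run contains all the others. Replace the run by a path from Lemma~\ref{lem:tree}(ii) for this cluster. It has length $O(\Delta_A)$, and it has at most $K+1$ edges because $|N(A)|<K$.

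If $\tau_A<\infty$, fix $v_A\in N(A)$ with $\mu_{v_A}\ge\tau_A$. Replace each $A$-hop by a path to $v_A$ followed by a path from $v_A$, both from Lemma~\ref{lem:tree}(ii). Mark $v_A$ as a stop, as well as every interior vertex $v\in N(A)$ with $\mu_v\ge\tau_A$. Each of the two paths has at most $K$ unmarked interior vertices. The total flow that stops at an anchor $v$ in this way is at most
\[
\sum_{A:\,v\in N(A),\ \tau_A\le\mu_v}\|\eta_A\|_1\le h\Gamma\mu_v .
\]

\emph{Spreading the stops.}
Replace each of these stops at $v$ by a detour $v\to j\to v$ that stops at $j$. Here the flow is divided among the clients $j$ in proportion to $\sum_{i:a(i)=v}\bar x_{ji}$. Client $j$ receives at most $2h\Gamma\sum_{i:a(i)=v}\bar x_{ji}$ units from $v$, and so at most $2h\Gamma$ units in total. By \eqref{eq:filter}, the detours have total length $O(h\Gamma n)$.

Also mark the first vertex of each path and the tail of each direct arc as stops. All stops are now clients. They cut the paths into segments. Apart from two detour edges, a segment consists of at most three parts: a direct arc or the end of an expanded hop, one replaced run, and the beginning of an expanded hop. So it has at most $R=3K+5$ edges. By (R3), the total length of all segments is $O(Kh\Gamma n)$.

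Replace each segment by one arc, and call the resulting flow $\chi$. By \eqref{eq:jensen},
\begin{equation}\label{eq:chi}
\sum_{p,p'}\chi_{pp'}\,\psi\bigl(d(p,p')/(6R)\bigr)=O(h\Gamma).
\end{equation}
Facility $i$ has no outflow and has inflow at most $s_i$. Client $j$ has outflow $o_j\le4h\Gamma$ and inflow $o_j-1$.

\emph{Shortening the paths.}
Start one unit of mass at each client, and let it follow a random walk that chooses outgoing arcs in proportion to $\chi$. By induction on time, the total mass that has visited $j$ never exceeds $1+(o_j-1)=o_j$. So the walks use each arc at most as much as $\chi$ does.

Let $\theta=1-1/(4h\Gamma)$. If the mass at every client $j$ at time $e$ is at most $\theta^eo_j$, then at time $e+1$ it is at most $\theta^e(o_j-1)\le\theta^{e+1}o_j$. Hence all mass reaches a facility. For a suitable $r=\Theta(h\Gamma L)$, at most $1/(2n)$ units need more than $r$ steps.

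Assign each client according to the endpoint of its walk. This respects the capacities. Put $\alpha=6Rr$. By Jensen's inequality and \eqref{eq:chi}, the walks with at most $r$ steps contribute $O(h\Gamma/r)\le1/2$ to $\sum x_{ji}\psi(d(j,i)/\alpha)$. The other walks contribute at most $1/2$, because $\psi(d)\le n$.
\end{proof}

\section{Symmetric Norms and Capacitated $k$-Means}\label{sec:norms}

We replace the norm by a convex cost. Such approximations of symmetric norms by Orlicz norms appear in~\cite[Appendix~B]{ANNRW17}. We include the short argument that we need.

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Let $f$ be the norm, and let $f_m$ be its value on a vector with $m$ ones and all other entries zero. Let $\mathcal M$ be the set of powers of two that are at most $|P|$. For a positive guess $G\ge\OPT$, put $\theta_m=G/f_m$ and
\[
\psi(r)=\frac1{|\mathcal M|}\sum_{m\in\mathcal M}\frac1m\Bigl(\frac r{\theta_m}-1\Bigr)^+ .
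\]
Truncate the metric at $n\theta_1$. Since $f_m\le mf_1$, we then have $\psi(d)\le n$ for all pairs.

By monotonicity, symmetry and convexity of $f$, the average of the $m$ largest distances in an optimal solution is at most $\theta_m$. So at most $m$ of its distances exceed $\theta_m$, and they sum to at most $m\theta_m$. Hence an optimal solution is a target solution.

Let $d_1\ge d_2\ge\cdots$ be the truncated distances in the solution from Theorem~\ref{thm:convex}. For each $m\in\mathcal M$, its guarantee gives $d_m/(\alpha\theta_m)-1\le|\mathcal M|$, and so $d_m=O(L\alpha\theta_m)$. In particular $d_1<n\theta_1$, so none of these distances was truncated. Splitting the sorted vector into the ranges $[m,2m)$ gives
\[
f(d_1,d_2,\dots)\le\sum_{m\in\mathcal M}d_mf_m=O(L^2\alpha G)=O(L^{17}G).
\]

If the largest distance in an optimal solution is $r>0$, then $rf_1\le\OPT\le nrf_1$. So one of polynomially many guesses lies in $[\OPT,2\OPT]$. If $\OPT=0$, use $G=f_1r/n$, where $r$ is the smallest positive distance, or $r=1$ if there is none. Then $d_1<r$, so the solution has cost zero. We try all guesses and return the best solution found.
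\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:means}]
Guess $G$ in the same way, take $\psi(r)=r^z/G$, and truncate the metric at $(nG)^{1/z}$. Theorem~\ref{thm:convex} gives a solution of truncated cost at most $\alpha^zG$. For fixed $z$ and large $n$, this is less than $nG$, so no distance in the solution was truncated.
\end{proof}

\begin{thebibliography}{ANNRW17}
\small

\bibitem[ABM+19]{Ada19} M.~Adamczyk, J.~Byrka, J.~Marcinkowski, S.~M. Meesum, and M.~W{\l}odarczyk. Constant-factor FPT approximation for capacitated $k$-median. ESA, 2019.

\bibitem[ABC+15]{An15} H.-C. An, A.~Bhaskara, C.~Chekuri, S.~Gupta, V.~Madan, and O.~Svensson. Centrality of trees for capacitated $k$-center. \emph{Math. Program.}, 2015.

\bibitem[ASS17]{ASS17} H.-C. An, M.~Singh, and O.~Svensson. LP-based algorithms for capacitated facility location. \emph{SIAM J. Comput.}, 2017.

\bibitem[ANN+17]{ANNRW17} A.~Andoni, H.~L. Nguyen, A.~Nikolov, I.~Razenshteyn, and E.~Waingarten. Approximate near neighbors for general symmetric norms. STOC, 2017. arXiv:1611.06222.

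\bibitem[Bar96]{Bar96} Y.~Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS, 1996.

\bibitem[BB00]{BB00} J.-D. Benamou and Y.~Brenier. A computational fluid mechanics solution to the Monge--Kantorovich mass transfer problem. \emph{Numer. Math.}, 2000.

\bibitem[CFLP00]{CFLP00} R.~Carr, L.~Fleischer, V.~Leung, and C.~Phillips. Strengthening integrality gaps for capacitated network design and covering problems. SODA, 2000.

\bibitem[CS19]{CS19} D.~Chakrabarty and C.~Swamy. Approximation algorithms for minimum norm and ordered optimization problems. STOC, 2019.

\bibitem[CGTS02]{CGTS02} M.~Charikar, S.~Guha, \'E.~Tardos, and D.~Shmoys. A constant-factor approximation algorithm for the $k$-median problem. \emph{J. Comput. Syst. Sci.}, 2002.

\bibitem[CMD26]{CMD26} K.~Cheng, G.~Mo, and H.~Ding. Constant-factor approximation for capacitated clustering in low dimension with $(1+\eps)k$ centers. arXiv:2610.40625, 2026.

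\bibitem[CA20]{CA20} V.~Cohen-Addad. Approximation schemes for capacitated clustering in doubling metrics. SODA, 2020.

\bibitem[CL19]{CL19} V.~Cohen-Addad and J.~Li. On the fixed-parameter tractability of capacitated clustering. ICALP, 2019.

\bibitem[CHK12]{CHK12} M.~Cygan, M.~Hajiaghayi, and S.~Khuller. LP rounding for $k$-centers with non-uniform hard capacities. FOCS, 2012.

\bibitem[DL26]{DL26} H.~Dai and S.~Li. Simpler algorithms for capacitated $k$-median with $(1+\eps)$-violations using new inequalities. arXiv:2610.23348, 2026.

\bibitem[DLP25]{DLP25} H.~Dai, S.~Li, and S.~Peng. On tight FPT time approximation algorithms for $k$-clustering problems. arXiv:2512.04614, 2025.

\bibitem[DL16]{DL16} G.~Demirci and S.~Li. Constant approximation for capacitated $k$-median with $(1+\eps)$-capacity violation. ICALP, 2016.

\bibitem[GVY96]{GVY96} N.~Garg, V.~Vazirani, and M.~Yannakakis. Approximate max-flow min-(multi)cut theorems and their applications. \emph{SIAM J. Comput.}, 1996.

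\bibitem[GLS88]{GLS88} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem[LR99]{LR99} T.~Leighton and S.~Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. \emph{J. ACM}, 1999.

\bibitem[Li15]{Li15} S.~Li. On uniform capacitated $k$-median beyond the natural LP relaxation. SODA, 2015.

\bibitem[Li16]{Li16} S.~Li. Approximating capacitated $k$-median with $(1+\eps)k$ open facilities. SODA, 2016.

\bibitem[LV92]{LV92} J.-H. Lin and J.~S. Vitter. Approximation algorithms for geometric median problems. \emph{Inf. Process. Lett.}, 1992.

\bibitem[PSS26]{PSS26} M.~Prabhu, C.~Schwiegelshohn, and S.~Shyam. The price of capacities for clustering coresets. arXiv:2612.07399, 2026.

\bibitem[PSSW26]{PSSW26} M.~Prabhu, C.~Schwiegelshohn, S.~Shyam, and E.~Waingarten. Coresets for capacitated clustering via dual concentration. arXiv:2611.09600, 2026.

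\bibitem[Sta69]{Sta69} R.~M. Starr. Quasi-equilibria in markets with non-convex preferences. \emph{Econometrica}, 1969.

\end{thebibliography}

\appendix

\section{Related Work}

The natural relaxation of capacitated $k$-median has an unbounded integrality gap. Li~\cite{Li15,Li16} strengthened it and obtained constant ratios with $(1+\eps)k$ centers, for uniform capacities and for soft capacities. Demirci and Li~\cite{DL16} instead exceed the capacities by a factor $1+\eps$. Dai and Li~\cite{DL26} obtain both kinds of guarantee for non-uniform hard capacities. Our convex-hull constraints are related to the local configuration constraints of~\cite{Li16,DL16}. The difference is that ours are defined recursively on clusters that may contain any number of centers.

For $k$-means with uniform capacities, Cohen-Addad~\cite{CA20} gave a quasi-polynomial-time approximation scheme in doubling metrics. Cheng, Mo and Ding~\cite{CMD26} gave polynomial-time algorithms with $(1+\eps)k$ centers. Their results for $k$-means cover uniform capacities in general metrics, and also non-uniform soft capacities in low dimension. Dai, Li and Peng~\cite{DLP25} study the same general problem as we do, in time $g(k,\eps)\,\mathrm{poly}(n)$.

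\section{Standard Tools}

The cells in the proof of Lemma~\ref{lem:tree} follow Bartal's hierarchical decomposition~\cite{Bar96}, with the following deterministic partitioning step.

\begin{lemma}[Region growing~\cite{LR99,GVY96}]\label{lem:region}
Let a graph on at most $n$ vertices have positive edge lengths $c_e$ and nonnegative edge weights $\omega_e$, and let $\Delta>0$. In deterministic polynomial time, one can partition the vertices into rooted parts with the following properties. Every vertex is within distance $\Delta$ of its root in the subgraph induced by its part. The edges between different parts have total weight $O(\Delta^{-1}\log n)\sum_e\omega_ec_e$.
\end{lemma}

\begin{lemma}[Ellipsoid method~{\cite[Section~6.4]{GLS88}}]\label{lem:gls}
Let $Q\subseteq\mathbb R^m$ be the convex hull of a set of $0/1$ vectors. Suppose that an oracle, given a rational point, either confirms that it lies in $Q$ or returns a separating inequality whose encoding length is polynomial in that of the query. Then one can find a point of $Q$, or decide that $Q$ is empty, in deterministic polynomial time with polynomially many queries.
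\end{lemma}

\end{document}
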